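\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cN{{\mathcal N}}
\def\11{{\mathbf 1}}
\def\eps{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dep}{\operatorname{dep}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{maintheorem}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Value sets of integer polynomials]{Value sets of integer polynomials in almost polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

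\begin{abstract}
Let $f$ be an integer polynomial of degree $d$ in $n$ variables with non-singular leading form. We prove that if $n\geq d^{O(\eps^{-1}\log\log d)}$, then $f$ takes at least $B^{(1-\eps)d}$ values on every subset of positive density of a large cube of side $B$. In particular, $f$ represents $\gg N^{1-\eps}$ integers of size at most $N$. Birch's method needs exponentially many variables for this. We also give bounds in polynomially many variables and for systems of polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Consider a polynomial $f\in\ZZ[x_1,\ldots,x_n]$ of degree $d\geq 2$ with leading form $F$. Its \emph{Birch rank} $\rho(f)$ is the codimension in $\CC^n$ of the set $\{\nabla F=0\}$, so that $\rho(f)=n$ if $F$ is non-singular. For a positive integer $B$ we put $[B]:=\{0,\ldots,B-1\}$ and
\[
\cN_B(v):=\#\{x\in[B]^n\mid f(x)=v\}.
\]

Igusa's conjecture on exponential sums modulo $p^m$ was meant as the first step towards a local-global principle for non-singular forms in more than $2d$ variables, see \cite{Ig} and the introduction of \cite{Ng}. On the local side much is known. Chambille and Nguyen \cite{CN} bounded these sums uniformly in $p$ and $m$ when the log-canonical threshold is at most $\frac12$. Cluckers, Musta\c{t}\u{a} and Nguyen \cite{CMN} treated all non-rational singularities, and \cite{Ng} gives bounds for rational ones. These results describe the values of $f$ modulo prime powers. For the integer values themselves, the expected asymptotic formula includes the following bound.

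\begin{conj}\label{conj}
If $f$ is a non-singular form and $n>2d$, then $\cN_B(v)=O(B^{n-d})$, uniformly in $v$. In particular, $f$ takes $\gg B^d$ values on $[B]^n$.
\end{conj}

Birch \cite{Bi} proved this bound for forms with $\rho(f)>(d-1)2^d$. His condition for the Hasse principle was improved in \cite{BP} and \cite{DW}, but it remains exponential in $d$, because each use of differencing halves the saving. Over function fields with a large constant field, Hase-Liu \cite{HL} needs only $O(d^2)$ variables, by a cohomological method with no known analogue over $\ZZ$. For sums of $d$-th powers $O(d)$ variables suffice \cite{CD}. For general forms over $\ZZ$, we know of no published result giving even $B^{d/2}$ values with a subexponential number of variables.

We will show that an almost polynomial number of variables gives nearly the full exponent.

\begin{maintheorem}\label{main1}
Let $0<\eps<1$ and let $f\in\ZZ[x_1,\ldots,x_n]$ have degree $d\geq2$ and Birch rank
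\[
\rho(f)\geq d^{\,(3\log_2\log_2 d+5)/\eps}.
\]
Then, as $B\to\infty$, uniformly over all sets $A\subset\ZZ$ with $\#A\leq B^{(1-\eps)d}$, we have
\[
\#\{x\in[B]^n\mid f(x)\in A\}=o(B^n).
\]
\end{maintheorem}

\begin{maintheorem}\label{main2}
Let $m\geq0$ be an integer and let $f\in\ZZ[x_1,\ldots,x_n]$ have degree $d\geq 2$ and Birch rank $\rho(f)\geq d^{m+1}$. Then the same conclusion holds for sets with $\#A\leq B^{a}$, for every
\[
a<3^{-m-1}d^{\,1-2^{-m}}.
\]
\end{maintheorem}

Thus polynomially many variables give the exponent $d^{1-\eps}$ for large $d$.

\begin{cor}\label{cor}
Let $f$ and $\eps$ be as in the Main Theorem \ref{main1}.
\begin{enumerate}
\item The polynomial $f$ represents $\gg N^{1-\eps}$ integers in $[-N,N]$.
\item All but $o(B^n)$ points $x\in[B]^n$ satisfy $\cN_B(f(x))\leq B^{n-d+\eps d}$.
\item Let $j\geq \eps d+1$ be an integer. The proportion of $x\in[B]^n$ for which $f(x)$ is divisible by no $j$-th power of a prime tends to $\prod_p(1-\nu(p^j)p^{-jn})$, where $\nu(p^j)$ is the number of zeros of $f$ modulo $p^j$.
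\end{enumerate}
\end{cor}

\begin{remark}
These results fall short of Conjecture \ref{conj}. They control typical values of $f$, not a prescribed one, so they give no Hasse principle. The rank that we need depends on $\eps$, and we do not know how to remove the factor $\log\log d$ from its exponent. The bounds improve on Birch's only for large $d$.
\end{remark}

The proof uses no Weyl differencing, and its only arithmetic input on $f$ is local. We write a point of $[B]^n$ as $x(t)$, where $x$ is a polynomial curve with small coefficients and $t$ is a random integer, and we exploit the congruences
\begin{equation}\label{cong}
f(x(t))\equiv f(x(a))\pmod{t-a}
\end{equation}
for many small integers $a$ at once. Suppose that $f$ takes only $B^{\theta d}$ values. In Section \ref{sec:comb} we show that the restriction of $f$ to a $k$-parameter family of points then carries only a fraction $\theta^k$ of the possible information. In Section \ref{sec:ent} we show that, once this fraction is small, each further parameter essentially \emph{squares} it, provided that we only ask to predict the values approximately modulo a random integer. After $\log_2\log_2 d$ squarings the fraction is below $1/d$, which contradicts the local input. Each parameter costs a factor $d$ in the Birch rank. Section \ref{sec:back} contains the background, Section \ref{sec:proof} completes the proofs, and Section \ref{sec:sys} treats systems.

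Several ingredients come from elsewhere. Recovering an integer from its residue to a random modulus underlies Gallagher's larger sieve \cite{Ga}. Using one random seed for a chain of such steps goes back to Nisan and Zuckerman \cite{NZ}. Dvir and Wigderson \cite{DvW} evaluate curves at random points to preserve entropy over finite fields; over $\ZZ$ this is related to the arithmetic Kakeya problem \cite{GR}. The depth in Section \ref{sec:comb} is the list version \cite{MSTY} of Littlestone's dimension \cite{Li}. Definition \ref{def:conf} was suggested by Walsh's inverse sieve theorem \cite{Wa}, which we do not use. A degeneration argument related to Lemma \ref{lem:dom} appears in \cite{HL}.

\section{Birch rank and entropy}\label{sec:back}

Throughout, $d\geq2$ is fixed, all polynomial maps have integer coefficients and degree at most $d$, and $|\cdot|$ is the maximum norm on vectors. The letter $Q$ denotes a fixed positive integer, to be chosen later.

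\subsection{Birch rank and polynomial curves}

Let $g:\AA^N\to\AA^R$ be a polynomial map and let $F=(F_1,\ldots,F_R)$ be its homogeneous part of degree $d$. We define $\rho(g)$ as the minimum, over $\mu\in\CC^R\setminus\{0\}$, of the codimension of $\{\nabla(\mu\cdot F)=0\}$ in $\CC^N$. We call $g$ \emph{dominant} if its Jacobian matrix has a non-zero $R\times R$ minor.

\begin{defn}
For $e\geq1$ we identify $\AA^{N(e+1)}$ with the space of curves $x(X)=x_0+x_1X+\cdots+x_eX^e$, where $x_j\in\AA^N$. We define
\[
g^{[e]}:\AA^{N(e+1)}\to\AA^{Rde},\qquad x\mapsto\big(g(x(Q)),g(x(2Q)),\ldots,g(x(deQ))\big).
\]
Iterating this gives a map $g^{[e_1,\ldots,e_s]}$. It sends a vector $x(X_1,\ldots,X_s)$ of polynomials, of degree at most $e_l$ in $X_l$, to the values of $g\circ x$ on the grid $\prod_l\{Q,2Q,\ldots,de_lQ\}$.
\end{defn}

\begin{lem}\label{lem:dom}
If $\rho(g)\geq Rd^s$, then $g^{[e_1,\ldots,e_s]}$ is dominant for all $e_1,\ldots,e_s\geq1$.
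\end{lem}

\begin{proof}
A non-zero minor for $F^{[e_1,\ldots,e_s]}$ is the leading form of the corresponding minor for $g^{[e_1,\ldots,e_s]}$. So we may assume that $g=F$.

Let $E$ and $E'$ be the spaces of multihomogeneous polynomials on $(\CC^2)^s$ of multidegree $(1,\ldots,1)$ and $(d-1,\ldots,d-1)$, respectively. Then $\dim E'=d^s$. For $y\in E^N$ consider the linear map
\[
J_y:\CC^N\to (E')^R,\qquad u\mapsto\sum_i u_i\,(\partial_iF)(y).
\]
We first show that $J_y$ is surjective for some $y$. For a non-zero linear form $\lambda$ on $(E')^R$, the set $Y_\lambda:=\{y\mid \lambda\circ J_y=0\}$ is a closed cone. Hence $\dim Y_\lambda$ is upper semicontinuous on the projective space of such $\lambda$. It is also invariant under $\mathrm{GL}_2(\CC)^s$. By Borel's fixed point theorem, its maximum is attained at a point fixed by a Borel subgroup. The dual of $E'$ is irreducible, and its only line stable under this subgroup is spanned by the evaluation at a point $\omega\in(\CC^2\setminus\{0\})^s$. So the maximum is attained at some $\lambda=\mu\otimes\mathrm{ev}_\omega$, for which
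\[
Y_\lambda=\{y\mid\nabla(\mu\cdot F)(y(\omega))=0\}.
\]
Therefore every $Y_\lambda$ has codimension at least $\rho(g)$. As $\lambda$ ranges over a projective space of dimension $Rd^s-1$, these cones do not cover $E^N$.

Choose $y$ with $J_y$ surjective, dehomogenise it, and put $x:=y(X_1^{e_1},\ldots,X_s^{e_s})$. The derivative of $x\mapsto F\circ x$ in the direction $X_1^{j_1}\cdots X_s^{j_s}u$ is
\[
X_1^{j_1}\cdots X_s^{j_s}\,(J_yu)(X_1^{e_1},\ldots,X_s^{e_s}).
\]
For $u\in\CC^N$ and $0\leq j_l<e_l$, these span all $R$-tuples of polynomials of degree less than $de_l$ in each $X_l$. Such tuples take arbitrary values on the grid.
\end{proof}

\subsection{Entropy and values modulo an integer}

We write $H$ for Shannon entropy and $I$ for mutual information, and use their standard properties \cite{CT}. For finitely valued random variables $V,Y,Z,C$ we have
\begin{equation}\label{common}
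I(Y;Z\mid C)\geq H(V\mid C)-H(V\mid Y,C)-H(V\mid Z,C).
\end{equation}
Indeed, $I(V;Y\mid C)\leq I(V,Z;Y\mid C)\leq I(Z;Y\mid C)+H(V\mid Z,C)$.

Our random variables will depend on a parameter $T\to\infty$ and take $T^{O(1)}$ values. We write $Y\approx Y'$ if the total variation distance between their laws tends to $0$. By coupling and Fano's inequality, the entropies of any function of $Y$ and of the same function of $Y'$ then differ by $o(\log T)$. The same follows for conditional entropies.

\begin{lem}\label{lem:digits}
Let $t\geq2$ and $N_0,\ldots,N_e\geq t$ be integers, and let $z_0,\ldots,z_e$ be independent, with $z_j$ uniform on $[N_j]$. The total variation distance between $\sum_j z_jt^j$ and the uniform law on $[N_et^e]$ is at most
\[
\sum_{j<e}\Big(\frac{t}{N_j}+\frac{N_jt^j}{N_et^e}\Big).
\]
\end{lem}

\begin{proof}
For $j<e$ replace $N_j$ by $t\lfloor N_j/t\rfloor$, at a cost of at most $t/N_j$. Then $z_j=r_j+ts_j$, with $r_j$ uniform on $[t]$ and independent of $s_j$. The sum $\sum_{j<e}r_jt^j+z_et^e$ is uniform on $[N_et^e]$. What remains is an independent shift of size at most $\sum_{j<e}N_jt^j$.
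\end{proof}

The next lemma is the local input. It is uniform in the prime and the exponent, as are the bounds of \cite{CN}, but it is much weaker than these.

\begin{lem}\label{lem:local}
Let $g:\AA^N\to\AA^R$ be dominant and let $x$ be uniform on $(\ZZ/q\ZZ)^N$. Then $H(g(x))=(R+o(1))\log q$ as $q\to\infty$.
\end{lem}

\begin{proof}
The upper bound is trivial, and $q$ has $o(\log q)$ distinct prime factors. By the Chinese remainder theorem it suffices to show that $H(g(x))\geq R\log q-O(1)$ when $q$ is a power of a prime $p$, uniformly in $p$ and $q$.

Give $x\in\ZZ_p^N$ the Haar measure, and let $\Theta$ be a non-zero $R\times R$ minor of the Jacobian matrix. Fix the $N-R$ variables that do not index columns of $\Theta$. By B\'ezout's theorem, each point of $\ZZ_p^R$ then has at most $d^R$ preimages with $\Theta\neq0$. The change of variables formula gives
\[
\int_{g(x)\equiv c\bmod q}|\Theta(x)|_p\,dx\leq d^Rq^{-R}
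\]
for every residue class $c$. If $\pi(c)$ is the probability of this class, it follows that $\EE\big(\pi(g(x))|\Theta(x)|_p\big)\leq d^Rq^{-R}$. By Jensen's inequality,
\[
H(g(x)\bmod q)\geq R\log q-R\log d-\EE(\ord_p\Theta(x))\log p .
\]
For $r\in\overline{\QQ}_p$ and an integer $j\geq0$, the set of $y\in\ZZ_p$ with $\ord_p(y-r)>j$ has measure at most $p^{-j-1}$. Hence $\EE\ord_p(y-r)\leq1/(p-1)$. Factoring in one variable at a time, we get $\EE\ord_p\Theta(x)\leq\ord_p(c_0)+\deg\Theta/(p-1)$, where $c_0$ is the lexicographically leading coefficient of $\Theta$. So the last term above is $O(1)$.
\end{proof}

\subsection{Confined maps}

A \emph{box} with \emph{lengths} $N_1,\ldots,N_N$ is a set $c+Q\prod_i[N_i]\subset\ZZ^N$, with $c\in\ZZ^N$. The uniform law on a box changes by $o(1)$ in total variation under an independent shift by a vector $y\in Q\ZZ^N$ with $y_i=o(N_i)$.

Let $T$ tend to infinity along a fixed sequence. From now on, $q$ is uniform on the integers in $(T,T+\log T]$ that are congruent to $1$ modulo $Q$. Note that $q-a\approx q$ for every fixed $a\in Q\ZZ$.

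\begin{defn}\label{def:conf}
Let $h$ be a non-decreasing, non-negative function, and let $\gamma\geq0$, $\sigma>0$ and $\Lambda\geq2$. A polynomial map $g:\AA^N\to\AA^R$ is \emph{$(h,\gamma,\sigma,\Lambda)$-confined} if the following holds for each fixed $\beta\in[2,\Lambda]$. For all large $T$ there are a box $\cB\subset[-T^{\beta+\sigma},T^{\beta+\sigma}]^N$, with all lengths at least $T^{\beta-\sigma}$, and a function $Z$ on $\cB$, such that
\begin{align*}
H(Z(x))&\leq(Rh(\beta)+o(1))\log T,\\
H(g(x)\bmod q\mid Z(x),q)&\leq(R\gamma+o(1))\log T,
\end{align*}
where $x$ is uniform on $\cB$ and independent of $q$.
\end{defn}

In words, information of cost $h(\beta)$ per component, given before the modulus is known, predicts all but a fraction $\gamma$ of the residue of $g(x)$. We write $h_\kappa$ for the function $\beta\mapsto\kappa\beta$. Taking $Z=g$ shows that the cost $h_d$ is always possible.

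\section{The first step by combinatorics}\label{sec:comb}

\subsection{The depth of a set of polynomials}

Fix integers $D\geq1$ and $K\geq2$ and a finite set $\Omega\subset\ZZ$. For a finite set $\cC\subset\ZZ[X]$ of polynomials of degree at most $D$, put $\cC_{a,c}:=\{P\in\cC\mid P(a)=c\}$.

\begin{defn}
The \emph{depth} of $\cC$ is defined recursively. We have $\dep\cC\geq0$ if $\cC$ is non-empty. We have $\dep\cC\geq j+1$ if there are $a\in\Omega$ and $K$ distinct integers $c$ with $\dep\cC_{a,c}\geq j$.
\end{defn}

Depth is monotone under inclusion, and it is at most $D+1$ by interpolation. An \emph{$\Omega$-line} in $\AA^k$ is a line obtained by fixing all coordinates but one at values in $\Omega$.

\begin{lem}\label{lem:count}
Let $k\geq1$ and suppose that $\#\Omega=2k(D+1)^{k+1}$ and $0\leq r:=\dep\cC\leq D$. Consider the polynomials in $\ZZ[X_1,\ldots,X_k]$ that have degree at most $D$ in each variable, are bounded by $V$ in absolute value on $\Omega^k$, and restrict to an element of $\cC$ on every $\Omega$-line. Their number is
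\[
O_{k,D}\big((2V+1)^{r^k}K^{k(D+1)^k}\big).
\]
\end{lem}

\begin{proof}
For $P\in\cC$ and $S\subset\Omega$, let $\cC(P,S)$ be the set of elements of $\cC$ that agree with $P$ on $S$. Call $a\in\Omega$ \emph{neutral} for $(P,S)$ if $\cC(P,S\cup\{a\})$ and $\cC(P,S)$ have the same depth. Say that $S$ \emph{pins} $P$ if there are at least $D+1$ neutral points. For a non-empty set $\cC'$ and a point $a$, fewer than $K$ values $c$ satisfy $\dep\cC'_{a,c}=\dep\cC'$. So, once $S$ and the values on $S$ are given, at most $2^{\#\Omega}K^{D+1}$ polynomials are pinned by $S$.

Let $a_1,\ldots,a_r$ be independent and uniform on $\Omega$, and put $S_j:=\{a_1,\ldots,a_j\}$. Suppose that none of $S_0,\ldots,S_r$ pins $P$. Then some point is not neutral for $(P,S_r)$, so $\dep\cC(P,S_r)\geq1$. The depth has therefore not dropped at all $r$ steps, and some $a_{j+1}$ is one of the at most $D$ neutral points for $(P,S_j)$. This has probability at most $rD/\#\Omega$.

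Now let $W$ be one of the polynomials to be counted. Choose points $a_{l,i}\in\Omega$ independently and uniformly, for $1\leq l\leq k$ and $1\leq i\leq D+1$. We require two properties for each direction $l$.
\begin{itemize}
\item The points $a_{l,1},\ldots,a_{l,D+1}$ are distinct.
\item On each line in direction $l$ whose other coordinates are among the chosen points of their directions, $W$ is pinned by $\{a_{l,1},\ldots,a_{l,j}\}$ for some $j\leq r$.
\end{itemize}
Those other coordinates are independent of the $a_{l,i}$. So the probability of failure is at most
\[
\frac{k(D+1)^2}{2\,\#\Omega}+\frac{k(D+1)^{k-1}rD}{\#\Omega}<1,
\]
and a suitable choice exists.

We encode $W$ by this choice, for which there are $O_{k,D}(1)$ possibilities, and by its $r^k$ values at the points with all indices $i\leq r$. Then, for $l=1,\ldots,k$ in turn, we specify $W$ on the lines in direction $l$ whose earlier coordinates have indices at most $D+1$ and whose later coordinates have indices at most $r$. On each of these at most $(D+1)^{k-1}$ lines, the values at $a_{l,1},\ldots,a_{l,r}$ are already known. So there are $O_{k,D}(K^{D+1})$ possibilities per line. At the end $W$ is known on a grid of side $D+1$, and hence determined.
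\end{proof}

\subsection{From few values to a confined map}

\begin{prop}\label{prop:first}
Let $0<\theta<1$ and $0<\delta\leq1$. Suppose that for infinitely many $B$ there is a set $A\subset\ZZ$ with $\#A\leq B^{\theta d}$, such that
\[
G:=\{x\in[B]^n\mid f(x)\in A\}
\]
has at least $\delta B^n$ elements. Let $k\geq1$, $\kappa>\theta^kd$, $0<\sigma\leq1$ and $\Lambda\geq2$. Then there are $e$, $Q$ and $\tau>0$ such that the $k$-fold iterate $f^{[e,\ldots,e]}$ is $(h_\kappa,0,\sigma,\Lambda)$-confined along the sequence $T=B^\tau$.
\end{prop}

We first fix the constants. Choose $0<\eta<\frac12$ so small that
\[
\theta':=\frac{\theta}{(1-\eta)^3}<1\qquad\text{and}\qquad(\theta'^k+\eta)d+\eta\leq\kappa.
\]
Put $\tau:=\eta/\Lambda$ and choose an integer
\[
e\geq\max\Big\{\frac{7}{\sigma\tau},\frac{k}{\eta\tau}\Big\}.
\]
Put $D:=de$ and $n_0:=2k(D+1)^{k+1}$. Choose an integer $w$ with
\begin{equation}\label{choicew}
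32\,kn_0^{k-1}\delta^{-2}w^{-1/2}<\eta(\delta/3)^k,
\end{equation}
and put $Q:=w!$ and $\Omega:=\{Q,2Q,\ldots,n_0Q\}$. Implied constants may depend on all of these and on $f$.

Now fix $\beta\in[2,\Lambda]$ and set
\[
M:=\lceil T^\beta\rceil,\quad U:=(B/M)^{1/e},\quad K:=\lceil U^{1-\eta}\rceil,\quad J:=\ZZ\cap\Big(U,U+\frac{U}{\log U}\Big].
\]
Then
\begin{equation}\label{sizes}
B^{(1-\eta)/e}\ll U\leq B^{1/e}\qquad\text{and}\qquad U^7\leq T^\sigma\leq M^{1/2}.
\end{equation}
Let $\cC$ be the set of $P\in\ZZ[X]$ of degree at most $D$, with coefficients bounded by $B^{d+1}$, such that $P(t)\in A$ for at least $\frac{\delta}{4}\#J$ values $t\in J$.

\begin{lem}\label{lem:depth}
For large $B$, if $\cC$ is non-empty, then $\dep\cC\leq\theta'D$.
\end{lem}

\begin{proof}
Let $r=\dep\cC$. Unfolding the definition gives a $K$-ary tree of height $r$. Each inner node carries a point $a\in\Omega$, and its $K$ outgoing edges carry distinct integers $c$. Each leaf carries some $P\in\cC$ with $P(a)=c$ all along its path.

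Call a leaf \emph{separated at $t$} if, at every node on its path, the label of its edge is incongruent modulo $t-a$ to the other $K-1$ labels. The difference of two labels at a node is non-zero and $O(B^{d+1})$, so it has $U^{o(1)}$ divisors. Hence each leaf is separated at all but $rKU^{o(1)}=o(\#J)$ values $t\in J$. By averaging, there is a $t\in J$ at which at least $\frac{\delta}{8}K^r$ leaves are separated and satisfy $P(t)\in A$.

Since $P(t)\equiv P(a)\bmod(t-a)$, two separated leaves have different values at $t$, as one sees at the node where their paths part. So $\frac{\delta}{8}K^r\leq B^{\theta d}$. By \eqref{sizes} this gives $r\leq\theta D/(1-\eta)^2+o(1)$.
\end{proof}

For a curve $x\in\ZZ[X]^n$, let $\Gamma(x)$ be the proportion of $t\in J$ with $x(t)\in G$. By a \emph{random curve} we mean $x_0+\cdots+x_eX^e$ with independent $x_j$, uniform on $[M]^n$. By Lemma \ref{lem:digits}, $x(t)$ is then within $o(1)$ of the uniform law on $[B]^n$, uniformly for $t\in J$. So $\EE\,\Gamma(x)\geq\delta-o(1)$, and for large $B$,
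\begin{equation}\label{goodcurve}
\Pr\big(\Gamma(x)\geq\delta/2\big)\geq\delta/3.
\end{equation}
We need many curves to meet $G$ often simultaneously. This will follow from the stability of $\Gamma$ under small perturbations.

\begin{lem}\label{lem:stable}
Let $x$ be a random curve. Uniformly over all $z\in\ZZ[X]^n$ with $|z(t)|\leq B/U^5$ for $t\in J$, we have
\[
\EE\big(\Gamma(x)-\Gamma(x+Qz)\big)^2\leq2w^{-1/2}+o(1).
\]
\end{lem}

\begin{proof}
Put $\Delta_t(v):=\11_G(v)-\11_G(v+Qz(t))$. The left hand side is the average over $s,t\in J$ of
\[
c(s,t):=\EE\,\Delta_s(x(s))\Delta_t(x(t)).
\]
Let $y$ be an independent curve of degree at most $e-1$, with independent coefficients uniform on $[\lfloor M/U^2\rfloor]^n$. Then $x+(X-s)y\approx x$, and this substitution does not change $x(s)$. By Lemma \ref{lem:digits}, $y(t)$ is within $o(1)$ of the uniform law on $[L]^n$, where $L:=\lfloor B/U^3\rfloor$. Averaging over $y$ first, we obtain
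\[
|c(s,t)|\leq\EE_{v\in[B]^n}\big|\EE_{u\in[L]^n}\Delta_t(v+(t-s)u)\big|+o(1).
\]
Put $\Phi(\alpha):=\EE_{u\in[L]^n}\exp(2\pi i\,u\cdot\alpha)$. The Cauchy-Schwarz inequality, Parseval's identity and $\#G\leq B^n$ give
\[
\big(\EE_s|c(s,t)|\big)^2\leq\sup_{\alpha\in[0,1]^n}\big|1-\exp(2\pi i\,Qz(t)\cdot\alpha)\big|^2\;\EE_s\big|\Phi((t-s)\alpha)\big|^2+o(1).
\]
Fix $\alpha$ and write $\|\cdot\|$ for the distance to $\ZZ^n$. Call $s$ resonant if $\|(t-s)\alpha\|\leq U/L$. For all other $s$, summing a geometric series gives $|\Phi((t-s)\alpha)|\leq1/U$.

If two distinct resonant values differ by at most $w$, then their difference divides $Q$, so $\|Q\alpha\|\ll U/L$. Since $|z(t)|\,U/L\ll1/U$, the first factor is then $o(1)$. Otherwise the proportion of resonant $s$ is at most $1/w+o(1)$. In both cases the product is at most $4/w+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
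Let $x^{(1)},\ldots,x^{(k)}$ be random curves that share their constant term $x_0$ and have otherwise independent coefficients. Let $\zeta(X_1,\ldots,X_k)$ have degree at most $e$ in each variable, with coefficients uniform on $[\lfloor M/U^6\rfloor]^n$ and independent of each other and of the curves. Put
\[
\xi:=\xi_0+Q\zeta,\qquad\text{where}\qquad\xi_0:=x_0+\sum_{l=1}^k\big(x^{(l)}(X_l)-x_0\big).
\]
Given $x_0$, the curves $x^{(l)}$ are independent and identically distributed. By \eqref{goodcurve} and H\"older's inequality, with probability at least $(\delta/3)^k$ we have $\Gamma(x^{(l)})\geq\delta/2$ for all $l$. This event depends only on $\xi_0$.

Since $\Omega\subset Q\ZZ$, the restriction of $\xi$ to an $\Omega$-line in direction $l$ has the form $x^{(l)}+Qz$ with $z\in\ZZ[X]^n$. Here $z$ is independent of $x^{(l)}$, and $|z(t)|\ll B/U^6+M\ll B/U^6$ on $J$. There are $kn_0^{k-1}$ such lines in all. By Lemma \ref{lem:stable}, Chebyshev's inequality and \eqref{choicew}, the probability that $|\Gamma(x^{(l)}+Qz)-\Gamma(x^{(l)})|>\delta/4$ on at least one of them is at most $\eta(\delta/3)^k$, for large $B$.

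We can therefore fix $\xi_0$ so that, with probability at least $1-\eta$ over $\zeta$, the restriction of $\xi$ to every $\Omega$-line has $\Gamma\geq\delta/4$. On this event, $f\circ\xi$ restricts to an element of $\cC$ on every $\Omega$-line. With $\xi_0$ fixed, $\xi$ is uniform on a box, and by \eqref{sizes} this box has the size required in Definition \ref{def:conf}.

Take $Z:=f^{[e,\ldots,e]}$, which has $R=D^k$ components. The second condition of Definition \ref{def:conf} holds with $\gamma=0$. All values of $f\circ\xi$ on $\Omega^k$ are $O(M^d)$. Splitting according to the above event and using the Lemmas \ref{lem:count} and \ref{lem:depth}, we get
\[
H(Z(\xi))\leq\theta'^kR\,d\log M+k(D+1)^k\log K+\eta R\,d\log M+O(1).
\]
As $D\geq2k$, we have $(D+1)^k\leq2R$. Moreover $\log K\leq(\log T)/(e\tau)$. So the middle term is at most $2\eta R\log T\leq\eta R\beta\log T$. The total is at most $\kappa R\beta\log T+O(1)$, by the choice of $\eta$.
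\end{proof}

\section{The second step by entropy}\label{sec:ent}

The following lemma is the heart of the paper. It uses the confinement of $g$ at two scales, and the two costs multiply.

\begin{lem}\label{lem:square}
Let $e\geq2$, $\gamma>0$ and $0<\sigma\leq\frac18$. If $g:\AA^N\to\AA^R$ is $(h,\gamma,\sigma,2e)$-confined, then $g^{[e]}$ is $(h',3\gamma,4\sigma,e)$-confined, where
\[
h'(\beta):=\frac{h(2e)}{\gamma de}\,h(\beta).
\]
\end{lem}

\begin{proof}
Fix $\beta\in[2,e]$ and put $\beta^*:=\beta+e-3\sigma\in[2,2e]$. Definition \ref{def:conf} at $\beta$ and at $\beta^*$ gives boxes
\[
\cB=c+Q\prod_i[N_i]\qquad\text{and}\qquad\cB^*=c^*+Q\prod_i[N_i^*],
\]
with functions $Z$ and $Z^*$. We extend both functions by a constant outside their boxes.

We first construct a box of curves that pass through $\cB$ at small arguments and through $\cB^*$ at arguments near $T$. Put $N_i':=\lceil N_i^*/T^e\rceil\geq T^{\beta-4\sigma}$. Choose $c'\in\ZZ^N$ with $c'\equiv c^*-c\bmod Q$ and $c'=c^*/T^e+O(1)$. Let
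\[
x(X):=c+c'X^e+Q\sum_{j=0}^ez_jX^j,
\]
where the $z_j$ are independent, $z_0$ is uniform on $\prod_i[N_i]$, and $z_1,\ldots,z_e$ are uniform on $\prod_i[N_i']$. The non-constant coefficients of $x$ are $O(T^{\beta-2\sigma})$. So $x$ is uniform on a box of the size required for the parameters $\beta$ and $4\sigma$.

Let $t$ be an independent copy of $q$, and let $a\in\{Q,2Q,\ldots,deQ\}$. Write $b$ and $b^*$ for uniform points of $\cB$ and $\cB^*$, independent of $q$. We claim that
\begin{equation}\label{laws}
(x(a),t-a)\approx(b,q)\qquad\text{and}\qquad(x(t),t-a)\approx(b^*,q).
\end{equation}
Indeed, $x(0)$ is uniform on $\cB$, and $x(a)-x(0)$ is an independent multiple of $Q$ of size $o(T^{\beta-\sigma})$. This gives the first statement. For the second, fix $t$. Since $N_i,N_i'\geq T^{3/2}$ and $N_i't^e\sim N_i^*$, Lemma \ref{lem:digits} shows that $\sum_jz_jt^j$ is within $o(1)$ of the uniform law on $\prod_i[N_i^*]$. As $t\equiv1\bmod Q$, the vector $c+c't^e-c^*$ is a multiple of $Q$. Its size is
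\[
O\big(T^{\beta+\sigma}+T^e+T^{\beta^*+\sigma-1}\log T\big)=o(T^{\beta^*-\sigma}).
\]
So $x(t)\approx b^*$, uniformly in $t$, and \eqref{laws} follows.

In the rest of the proof we measure entropy in units of $\log T$. Put $Y:=Z^*(x(t))$ and $Z_a:=Z(x(a))$. As in \eqref{cong}, the residue
\[
V_a:=g(x(a))\bmod(t-a)
\]
is also the residue of $g(x(t))$. So \eqref{laws} gives
\begin{align*}
H(Z_a)&\leq Rh(\beta)+o(1),&H(V_a\mid Z_a,t)&\leq R\gamma+o(1),\\
H(Y)&\leq Rh(2e)+o(1),&H(V_a\mid Y,t)&\leq R\gamma+o(1).
\end{align*}

Choose points $a_1,a_2,\ldots$ in $\{Q,\ldots,deQ\}$ one after another, for as long as possible, subject to
\[
H(V_{a_j}\mid Z_{a_1},\ldots,Z_{a_{j-1}},t)>3R\gamma.
\]
For large $T$ no point is chosen twice, so the process stops after some number $r\leq de$ of steps. By \eqref{common}, each chosen point satisfies
\[
I(Y;Z_{a_j}\mid Z_{a_1},\ldots,Z_{a_{j-1}},t)\geq R\gamma-o(1).
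\]
By the chain rule, the sum of the left hand sides is at most $H(Y)$. Hence $r\leq h(2e)/\gamma+o(1)$.

Let $Z':=(Z_{a_1},\ldots,Z_{a_r})$. This is a function of the curve $x$ alone, and
\[
H(Z')\leq rRh(\beta)+o(1)\leq Rde\,h'(\beta)+o(1).
\]
Since the process has stopped, $H(V_a\mid Z',t)\leq3R\gamma$ for every $a$. As $(x,t-a)\approx(x,q)$, it follows that
\[
H(g(x(a))\bmod q\mid Z',q)\leq3R\gamma+o(1).
\]
Summing over the $de$ points $a$ gives the second condition of Definition \ref{def:conf} for $g^{[e]}$.
\end{proof}

\begin{prop}\label{prop:second}
Let $m\geq0$ and suppose that $g^{[e_1,\ldots,e_m]}$ is dominant for all $e_1,\ldots,e_m\geq 1$. If $g$ is $(h_\kappa,3^{-m-1},\frac12 4^{-m},2^{m+1})$-confined, then
\[
\kappa\geq3^{-m-1}d^{\,1-2^{-m}}.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:square} successively with $e=2^m,2^{m-1},\ldots,2$. After $l$ steps we have a map $g_l$ which is $(h_{\kappa_l},\gamma_l,\frac124^{l-m},2^{m+1-l})$-confined, where
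\[
\gamma_l=3^{l-m-1},\qquad\kappa_0=\kappa,\qquad\kappa_{l+1}=\frac{2\kappa_l^2}{\gamma_ld}.
\]
The numbers $\psi_l:=2\kappa_l/(3\gamma_ld)$ satisfy $\psi_{l+1}=\psi_l^2$.

The map $g_m$ is dominant; let $R$ be its number of components. At $\beta=2$ its box has lengths at least $T^{3/2}$, and $q$ is coprime to $Q$. So a uniform point $x$ of this box is within $o(1)$ of being uniform modulo $q$. Lemma \ref{lem:local} gives
\[
(R-o(1))\log T\leq H(g_m(x)\bmod q\mid q)\leq\big(R(2\kappa_m+\gamma_m)+o(1)\big)\log T.
\]
As $\gamma_m=\frac13$, we get $\kappa_m\geq\frac13$, that is, $\psi_m\geq2/(3d)$. Therefore $\psi_0\geq\frac23d^{-2^{-m}}$, which is the stated bound.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

Both main theorems are special cases of the following statement.

\begin{thm}\label{thm:general}
Let $k\geq1$ and $m\geq0$ be integers, let $\rho(f)\geq d^{k+m}$, and let $\theta>0$ satisfy
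\[
\theta^k<3^{-m-1}d^{-2^{-m}}.
\]
Then $\#\{x\in[B]^n\mid f(x)\in A\}=o(B^n)$, uniformly over all $A\subset\ZZ$ with $\#A\leq B^{\theta d}$.
\end{thm}

\begin{proof}
If not, the hypothesis of Proposition \ref{prop:first} holds for some $\delta>0$. Choose $\kappa$ with
\[
\theta^kd<\kappa<3^{-m-1}d^{\,1-2^{-m}}.
\]
That proposition gives a $k$-fold iterate $g=f^{[e,\ldots,e]}$ which is $(h_\kappa,0,\frac124^{-m},2^{m+1})$-confined. The same then holds with $3^{-m-1}$ in place of $0$. By Lemma \ref{lem:dom}, applied to $f$ with $s=k+m$, all $m$-fold iterates of $g$ are dominant. This contradicts Proposition \ref{prop:second}.
\end{proof}

\begin{proof}[Proof of the Main Theorem \ref{main2}]
Take $k=1$ and $\theta=a/d$ in Theorem \ref{thm:general}; we may assume that $a>0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem \ref{main1}]
Take
\[
\theta=1-\eps,\qquad m=\lceil\log_2\log_2d\rceil,\qquad k=\lceil\eps^{-1}\log(2\cdot3^{m+1})\rceil.
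\]
Then $d^{-2^{-m}}\geq\frac12$ and $\theta^k<\exp(-\eps k)\leq\frac123^{-m-1}$. Moreover
\[
k+m\leq\eps^{-1}(2.1\,m+2.8)\leq\eps^{-1}(3\log_2\log_2d+5).
\]
So Theorem \ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Main Theorem \ref{main1} shows that $f([B]^n)$ has more than $B^{(1-\eps)d}$ elements for large $B$. They are all $O(B^d)$, which gives (1). At most $B^{(1-\eps)d}$ integers $v$ have $\cN_B(v)>B^{n-d+\eps d}$, which gives (2).

For (3), note that $j\geq2$. Any fixed finite set of primes is handled by the Chinese remainder theorem. It therefore suffices to show that the number of $x\in[B]^n$ with $p^j\mid f(x)$ for some prime $p>w$ is $O(B^n/w)+o(B^n)$, for large fixed $w$.

The number of integers of size $O(B^d)$ that are divisible by $p^j$ for some $p>B$ is $1+o(B^{d+1-j})$. This is at most $B^{(1-\eps)d}$ for large $B$. So these primes contribute $o(B^n)$, by the Main Theorem \ref{main1}.

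Now let $w<p\leq B$. The variety $\{\nabla f=0\}$ has codimension at least $\rho(f)\geq2$, so $O(B^n/p^2)$ points satisfy $\nabla f(x)\equiv0\bmod p$. If some $\partial_if(x)$ is non-zero modulo $p$ and $p^2\mid f(x)$, then Hensel's lemma leaves at most $d$ classes modulo $p^2$ for $x_i$, once the other coordinates are fixed. Hence $p$ contributes $O(B^n/p^2+B^{n-1})$. The sum over these primes is $O(B^n/w+B^n/\log B)$.
\end{proof}

\section{The version of the Main Theorem \ref{main2} for systems}\label{sec:sys}

Section \ref{sec:comb} is specific to one polynomial, but Section \ref{sec:ent} applies to any map. It gives a bound for the value set of a system, under a rank condition that is linear in the number of polynomials.

\begin{thm}
Let $m\geq0$ and let $g:\AA^n\to\AA^R$ be a polynomial map of degree $d\geq2$ with integer coefficients and $\rho(g)\geq Rd^{m+1}$. Then, for all large $B$,
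\[
\#g([B]^n)>B^{\theta Rd},\qquad\text{where}\qquad\theta=9^{-m-2}d^{-2^{-m}}.
\]
\end{thm}

\begin{proof}
Suppose that this fails for infinitely many $B$. Put $Q=1$, $e=2^{m+1}$ and $T=B^{1/(2e)}$. For $\beta\in[2,2e]$, take the box $[\lceil T^\beta\rceil]^n\subset[B]^n$ and the function $Z=g$. This shows that $g$ is $(h,3^{-m-2},\frac124^{-m-1},2e)$-confined, with $h(\beta)=d\min\{\beta,2e\theta\}$.

By Lemma \ref{lem:square}, the map $g^{[e]}$ is $(h_\kappa,3^{-m-1},\frac124^{-m},2^{m+1})$-confined, with
\[
\kappa=2\cdot3^{m+2}\,\theta d=\tfrac23\cdot3^{-m-1}d^{\,1-2^{-m}}.
\]
All $m$-fold iterates of $g^{[e]}$ are dominant by Lemma \ref{lem:dom}. This contradicts Proposition \ref{prop:second}.
\end{proof}

\end{document}
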